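\documentclass[12pt,twoside,a4paper]{amsart}
\usepackage{amssymb,amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\numberwithin{equation}{section}

\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ind}{ind}

\begin{document}

\title{Tight measurable maps, a classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the measurable maps between Shilov boundaries that preserve maximal triples. If the domain has no disc factor, they are the boundary values of the tight holomorphic totally geodesic maps. It follows that maximal representations of all lattices in $SU(n,1)$, $n\geq 2$, are superrigid.
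\end{abstract}

\maketitle

\section{Introduction}
Let $\Gamma$ be a lattice in $SU(n,1)$, $n\geq2$, and let $\rho$ be a representation of $\Gamma$ in a Hermitian Lie group with maximal Toledo invariant. It has been conjectured, see \cite{Poz}, that $\rho$ extends to $SU(n,1)$ up to a compact factor. For targets of rank one this was proved by Burger and Iozzi \cite{BI1} and by Koziarz and Maubon \cite{KM1}. For cocompact lattices it was proved by Koziarz and Maubon \cite{KM2} and by Chaput and Maubon \cite{CM}. For arbitrary lattices and target $SU(p,q)$, Pozzetti \cite{Poz} proved it provided that the Zariski closure of the image has no factor of tube type.

The possible extensions correspond to the tight holomorphic totally geodesic maps, which were classified by Hamlet \cite{H1}. Hamlet, Okuda and Pozzetti \cite{H2,HO,HP} later showed that a positive tight totally geodesic map is holomorphic if its domain has no disc factor. A maximal representation, however, only provides a measurable map between Shilov boundaries. In rank one such maps are understood by Cartan's theorem on chains and its measurable version \cite{BI1}. Pozzetti \cite{Poz} proved that a chain preserving map from the sphere to the Shilov boundary of $SU(p,q)$, $1<p<q$, is rational if its image is Zariski dense.

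We show that Hamlet's classification holds for measurable boundary maps, for all domains without disc factors and all targets. No continuity, equivariance or density is assumed. We also describe exactly what disc factors add. The conjecture follows for all lattices and all targets.

\section{Description of the problem}\label{descr}
We realize a Hermitian symmetric space $\X$ of noncompact type as a bounded convex circled domain. Let $r_\X$ be its rank, $G_\X$ the identity component of its automorphism group and $K_\X$ the stabilizer of $0$. The group $K_\X$ is unitary and contains the scalars $\T=\partial\D$. It is transitive on the Shilov boundary $S_\X$, which we equip with the invariant probability measure. Two points of $S_\X$ are \emph{transverse} if they form a pair in the open $G_\X$-orbit. We write $\B^n$ for the unit ball of $\C^n$, and we count a point as a space of rank $0$.

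Let $\beta(a,b,c)$ be the integral of the K\"ahler form over a geodesic triangle, the minimal holomorphic sectional curvature being $-1$ on every factor. Then $\sup\beta=\pi r_\X$, and $\beta$ extends continuously to pairwise transverse triples in $S_\X$ \cite{DT,CO}. Such a triple is \emph{maximal} if $\beta=\pi r_\X$. The maximal triples form one $G_\X$-orbit. They are the positively oriented triples on the boundaries of the \emph{diagonal discs} $\zeta\mapsto g(\zeta e)$, where $g\in G_\X$ and $e\in S_\X$.

\begin{df}
A Borel map $\phi\colon S_\X\to S_\Y$ is \emph{tight} if it sends almost every maximal triple to a maximal triple. Equivalently, for each maximal triple $(x,y,w)$, the triple $(\phi(gx),\phi(gy),\phi(gw))$ is maximal for almost every $g\in G_\X$.
\end{df}

As in \cite{H1}, a \emph{tight holomorphic map} is a holomorphic totally geodesic map $f\colon\X\to\Y$ with $\sup f^*\beta=\pi r_\Y$. Such a map is linear once $f(0)=0$, and it takes diagonal discs to diagonal discs \cite{BIW,H1}. Its boundary values therefore send every maximal triple to a maximal triple. This gives the ``if'' parts of our main result.

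\begin{thm}\label{main}
Let $\X=\X_0\times\D^l$ and $\Y$ be Hermitian symmetric spaces of noncompact type, where $\X_0$ has no disc factor. Let $\phi\colon S_\X\to S_\Y$ be a Borel map.
\begin{enumerate}
\item If $l=0$, then $\phi$ is tight if and only if it agrees almost everywhere with the boundary values of a tight holomorphic map $\X\to\Y$.
\item In general, $\phi$ is tight if and only if there are spaces $\Y_1,\dots,\Y_l$ of tube type, tight maps $\gamma_j\colon\T\to S_{\Y_j}$ and a tight holomorphic map $f\colon\X_0\times\Y_1\times\dots\times\Y_l\to\Y$ such that almost everywhere
\[
\phi(x,\zeta_1,\dots,\zeta_l)=f(x,\gamma_1(\zeta_1),\dots,\gamma_l(\zeta_l)).
\]
\end{enumerate}
\end{thm}

The curves $\gamma_j$ cannot be avoided, since every orientation preserving homeomorphism of $\T$ is tight.

For a lattice $\Gamma<SU(n,1)$ and a representation $\rho\colon\Gamma\to G_\Y$, pull back the bounded K\"ahler class of $G_\Y$ and transfer it to $SU(n,1)$. The result is $i_\rho$ times the bounded K\"ahler class of $SU(n,1)$, with $|i_\rho|\le r_\Y$. We call $\rho$ \emph{maximal} if $i_\rho=r_\Y$. The case $i_\rho=-r_\Y$ reduces to this one by conjugating the complex structure.

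\begin{cor}\label{lattice}
Let $\Gamma<SU(n,1)$, $n\geq2$, be any lattice and let $\rho\colon\Gamma\to G_\Y$ be maximal. Then there is a $\rho$-equivariant tight holomorphic map $\B^n\to\Y$. If $\rho_0\colon SU(n,1)\to G_\Y$ is the associated homomorphism, then $\rho(\gamma)=\rho_0(\gamma)\chi(\gamma)$, where $\chi$ is a homomorphism into a compact group centralizing the image of $\rho_0$.
\end{cor}

The possible targets are thus the same as for cocompact lattices \cite{KM2,CM}. Every irreducible factor of $\Y$ belongs to $SU(p,q)$ with $q\geq np$, or to $E_{6(-14)}$ with $n=2$. In particular no factor is of tube type.

In section \ref{red} we reduce Theorem \ref{main} to two lemmas on second differences. Section \ref{tools} contains criteria for a triple to be maximal or nearly so. The two lemmas are proved in sections \ref{compl} and \ref{ball}, and Corollary \ref{lattice} in section \ref{reps}.

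\section{Reduction of the problem}\label{red}
The reduction rests on three lemmas. We first set up the coordinates needed to state them, referring to \cite{FK,Loos} for the structure theory.

Fix $e\in S_\X$. Its Peirce space is the complexification of a Euclidean Jordan algebra $V=V_\X$ of rank $r_\X$, with unit $e$ and open positive cone $\Omega=\Omega_\X$. We order $V$ by $\overline\Omega$. For an idempotent $c$, let $V(c)$ be the Peirce subalgebra with unit $c$. The \emph{support} of $v\in\overline\Omega$ is the smallest $c$ with $v\in V(c)$. The rank is subadditive on $\overline\Omega$.

The Cayley transform sends the point $e$ to infinity, so we also call this point $\infty$. It identifies the points of $S_\X$ transverse to $\infty$ with a group $N=N_\X=U\times V$,
\[
(u,t)(u',t')=(u+u',\,t+t'+2\operatorname{Im}H(u,u')).
\]
Here $H\colon U\times U\to V_\C$ is Hermitian, and $H(u,u)\in\overline\Omega\setminus\{0\}$ for $u\neq0$. We regard $V$ as a central subgroup and write $x+v$ for $x(0,v)$. The element $t\in V$ corresponds to $(t-ie)(t+ie)^{-1}\in S_\X$. The stabilizer of $\infty$ contains the left translations of $N$ and a linear group that is transitive on $\Omega$. Moreover, see Lemma \ref{chart},
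\begin{equation}\label{maxchart}
(\infty,a,b)\text{ is maximal}\iff a^{-1}b\in\Omega.
\end{equation}

From now on $\phi\colon S_\X\to S_\Y$ is tight, $G=G_\X$, $K=K_\X$ and $r=r_\Y$. Choose a Borel map $\kappa\colon S_\Y\to K_\Y$ with $\kappa(a)a=\infty$, and put
\[
\phi_g(x)=\kappa(\phi(g\infty))\,\phi(gx),\qquad g\in G.
\]
We choose $g$ at random, according to a left $K$-invariant probability measure equivalent to Haar measure. Since translations are continuous in $L^1_{loc}(G)$, the random variable $\phi_g(x)$ is continuous in probability as a function of $x$. For each $x\in N_\X$ we have almost surely $\phi_g(x)\in N_\Y$, and we write
\[
\phi_g(x)=(u(x),F(x)),\qquad \Delta_vF(x)=F(x+v)-F(x).
\]
Statements about $u$ and $F$ are meant to hold almost surely for each fixed choice of the arguments. As $\phi_{gx}(y)=\phi_g(xy)$, a statement proved at the base point $0\in N_\X$ holds at every base point.

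By \eqref{maxchart} and continuity in probability we have $u(x+v)=u(x)$ for all $v\in V_\X$, and
\begin{equation}\label{mono}
\Delta_vF(x)\in\Omega_\Y\ \text{ for } v\in\Omega_\X,\qquad
\Delta_vF(x)\in\overline\Omega_\Y\ \text{ for } v\in\overline\Omega_\X.
\end{equation}
Call $v,w\in\overline\Omega_\X$ \emph{complementary} if $v+w\in\Omega_\X$ and $\rk v+\rk w=r_\X$.

\begin{lma}\label{lma1}
If $v,w$ are complementary, then $\Delta_v\Delta_wF=0$ and $\rk\Delta_vF(0)+\rk\Delta_wF(0)=r$. For $s<s'$, the element $F(s'v)-F(sv)$ has the same support as $\Delta_vF(0)$.
\end{lma}

Lemma \ref{lma1} separates the factors of $\X$, and it will show that $F$ is affine along the factors of higher rank. The remaining factors of $\X_0$ are covered by the next lemma.

\begin{lma}\label{lma2}
If $v,w$ lie on the line in $V_\X$ belonging to a factor $\B^n$ with $n\geq2$, then $\Delta_v\Delta_wF=0$.
\end{lma}

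These two lemmas extend $\phi$ over diagonal discs, and the third glues the extensions together. For the ball it goes back to Nagel and Rudin \cite{NR}.

\begin{lma}\label{lma3}
Let $\psi$ be a bounded Borel function on $S_\X$. Suppose that, for almost every $g$, the function $\zeta\mapsto\psi(g(\zeta e))$ on $\T$ is the boundary function of a bounded holomorphic function $\psi_g$ on $\D$. Then the Poisson integral $\hat\psi(g0)=\int\psi(gx)\,dx$ is holomorphic on $\X$, and for almost every $g$ we have $\hat\psi(g(\zeta e))=\psi_g(\zeta)$ on $\D$.
\end{lma}

\begin{proof}
Let $\mathcal A$ consist of those $\psi'\in L^2(S_\X)$ for which no translate $\psi'\circ g$ has a component of negative weight under $\T$. This is a closed $G$-invariant subspace. It contains $\psi$, by Fubini's theorem and continuity in $g$.

We claim that a $\T$-invariant $\psi'\in\mathcal A$ is constant. We may assume that $\psi'$ is $K$-finite, hence smooth. In $\mathfrak g_\C=\mathfrak p^-+\mathfrak k_\C+\mathfrak p^+$ one summand, say $\mathfrak p^-$, lowers the weight and so annihilates $\psi'$. Modulo the left ideal generated by $\mathfrak p^-$, the Casimir element of $\mathfrak g$ is a multiple of the generator of $\T$ minus the sum of the squares of a basis of $\mathfrak k$. The Casimir element acts on $C^\infty(S_\X)$ by a scalar, because this space lies in a principal series. The scalar is $0$, as one sees on the constants. So the sum of squares annihilates $\psi'$, which is therefore $K$-invariant.

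Applying the claim to the $\T$-averages of the functions $\psi\circ g$, we get $\psi_g(0)=\hat\psi(g0)$ for almost every $g$. Replace $g$ by $gg_1$, with $g_1$ in the copy of $SU(1,1)$ acting on $\D e$. By Fubini's theorem and continuity, $\hat\psi(g(\zeta e))=\psi_g(\zeta)$ for almost every $g$ and all $\zeta$. Since $\hat\psi$ is smooth, $\bar\partial\hat\psi$ vanishes on the tangent vectors of all diagonal discs. These span every tangent space.
\end{proof}

We now assume Lemmas \ref{lma1} and \ref{lma2}. Write $e=e_0+e_1+\dots+e_l$ according to the decomposition $\X=\X_0\times\D^l$.

\begin{prop}\label{circles}
For almost every $g\in G_{\X_0}$ there are $g'\in G_\Y$, orthogonal idempotents $c_0,\dots,c_l\in V_\Y$ with sum $e$, and tight maps $\gamma_j\colon\T\to S_{\Y_j}$, where $\Y_j=\Y\cap V(c_j)_\C$ and $1\le j\le l$, such that
\[
g'\phi(g(\zeta_0e_0),\zeta_1,\dots,\zeta_l)=\zeta_0c_0+\gamma_1(\zeta_1)+\dots+\gamma_l(\zeta_l)
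\]
almost everywhere on $\T^{l+1}$.
\end{prop}

\begin{proof}
For fixed $v$, the $w$ with $\Delta_v\Delta_wF=0$ form a closed subgroup of $V_\X$. Let $v,w\in\overline\Omega_\X$ have rank one. If they are not proportional, then the support $c$ of $v+w$ has rank two, and $w+\eps(e-c)$ is complementary to $v$ for $\eps>0$. Hence $\Delta_v\Delta_wF=0$ by Lemma \ref{lma1}. If they are proportional and lie in $V_{\X_0}$, the same holds: by a limit in a factor of higher rank, and by Lemma \ref{lma2} in a factor of rank one.

The elements of rank one generate $V_\X$. With $F_j(t)=F(te_j)-F(0)$ we therefore get
\[
F\Big(\sum t_je_j\Big)=F(0)+t_0F_0(1)+F_1(t_1)+\dots+F_l(t_l).
\]
For almost every $g\in G$ this holds for almost all $(t_j)$. Apply an element of the stabilizer of $\infty$ to arrange that $\phi_g(0)=0$ and $\sum F_j(1)=e$, and put $c_j=F_j(1)$. By Lemma \ref{lma1}, the ranks of $c_j$ and $e-c_j$ add up to $r$. So the $c_j$ are idempotents, and they are orthogonal because their sum is $e$. By the same lemma, the increments of $F_j$ lie in the open cone of $V(c_j)$, so $F_j$ defines a tight curve in $S_{\Y_j}$. Now undo the Cayley transforms, and absorb the disc components of $g$ into the $\gamma_j$.
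\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $l=0$. By Proposition \ref{circles}, Lemma \ref{lma3} applies to the coordinates of $\phi$. It gives a holomorphic map $f=\hat\phi\colon\X\to\overline\Y$ such that, for almost every $g$, the map $\zeta\mapsto f(g(\zeta e))$ is a diagonal disc with the boundary values prescribed by $\phi$. By the maximum principle, $f(\X)\subset\Y$.

Take $g$ such that this holds for $gk$, for almost every $k\in K$. Choose $g'\in G_\Y$ so that $f_1=g'fg$ fixes $0$. A diagonal disc fixing $0$ is linear, so $\zeta\mapsto f_1(\zeta x)$ is linear for almost every $x\in S_\X$. The homogeneous components of $f_1$ of degree other than one thus vanish on $S_\X$, hence everywhere. So $f_1$ is linear, and $\phi$ agrees almost everywhere with the boundary values of $f$.

Linearity also shows that $f$ intertwines the geodesic symmetries at $g0$ and $f(g0)$. This holds for almost every $g$, hence for all $g$. The second fundamental form of $f$ is then equal to its own negative, so $f$ is totally geodesic. It is tight because its image contains a diagonal disc. This proves (1).

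Now let $l>0$. If $\X_0$ is a point, Proposition \ref{circles} already gives (2), since a holomorphic totally geodesic embedding of equal rank is tight \cite{H1}. Otherwise put $\zeta=(\zeta_1,\dots,\zeta_l)$ and $\gamma(\zeta)=\sum\gamma_j(\zeta_j)$. Let $\Y_0$ be the intersection of $\Y$ with the Peirce $0$-space of $c_1+\dots+c_l$. The smallest face of the convex body $\overline\Y$ containing $\gamma(\zeta)$ is $\gamma(\zeta)+\overline\Y_0$, and $G_\Y$ permutes the faces \cite{Loos}. Lemma \ref{lma3}, applied on $\X_0$, gives
\[
\int\phi(gx,\zeta)\,dx=g'^{-1}\gamma(\zeta)
\]
for almost all $g$ and $\zeta$. A face contains the barycentre of a measure exactly when it carries the measure. Hence, for almost all $g$ and $\zeta$,
\begin{itemize}
\item[$(*)$] the smallest face containing almost all values of $g'\phi(\cdot,\zeta)$ is $\gamma(\zeta)+\overline\Y_0$.
\end{itemize}
Fix one such $g$ and write $g'\phi(x,\zeta)=\phi'(x,\zeta)+\gamma(\zeta)$. Addition embeds $\Y_0\times\dots\times\Y_l$ in $\Y$. This embedding is holomorphic, isometric, totally geodesic and of equal rank, so $\phi'\colon S_\X\to S_{\Y_0}$ is tight.

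By $(*)$, for almost every $\zeta$ no proper face of $\overline\Y_0$ contains almost all values of $\phi'(\cdot,\zeta)$. Applying $(*)$ to $\phi'$, we see that the idempotents $c_1,\dots,c_l$ attached to $\phi'$ vanish for almost every $g$. So $\phi'$ does not depend on $\zeta$. By (1) it comes from a tight holomorphic map $f_0\colon\X_0\to\Y_0$, and we take $f(x,y_1,\dots,y_l)=g'^{-1}(f_0(x)+\sum y_j)$.
\end{proof}

\section{Criteria for maximality}\label{tools}
Let $h(a,b)=1-\langle a,b\rangle+\cdots$ be the generic norm of $\Y$. It is a sum of polynomials of bidegrees $(j,j)$, $j\le r$, in $(a,\bar b)$, and it equals $\prod(1-a_j\bar b_j)$ on a maximal polydisc. It has no zeros on $\Y\times\overline\Y$, and $a,b\in S_\Y$ are transverse exactly when $h(a,b)\neq0$. By \cite{DT,CO},
\begin{equation}\label{area}
\beta(a,b,c)=2\big(\arg h(a,b)+\arg h(b,c)+\arg h(c,a)\big),
\end{equation}
where $\arg h$ is the continuous branch vanishing at the origin. For pairwise transverse points of $S_\Y$ put
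\begin{align*}
\ell(a,b)&=\pi r-2\arg h(a,b),\\
m(a,b,c)&=\ell(a,b)+\ell(b,c)-\ell(a,c)=\pi r-\beta(a,b,c).
\end{align*}
The function $\ell$ is bounded and continuous, and $\ell(a,b)+\ell(b,a)=2\pi r$. The function $m$ is nonnegative, $G_\Y$-invariant and cyclically symmetric, and it vanishes exactly on the maximal triples. We use the same notation on every domain.

A \emph{chain} is a circle in which a complex affine line meets $\partial\B^n$. On $\partial\B^n$, the number $\ell(a,b)$ is the angle from $a$ to $b$ along the chain through them.

\begin{lma}\label{length}
There is a constant $C$ such that $|a-b|\le C\ell(a,b)$ for all transverse $a,b\in S_\Y$.
\end{lma}

\begin{proof}
Expand $\log h(ta,c)$ in homogeneous terms, average over $\T$ and let $t\uparrow1$. This gives $\int\ell(a,c)\,dc=\pi r$ and $\int\ell(a,c)\,c\,dc=-iTa$, where $Ta=\int\langle a,c\rangle c\,dc$. Hence
\[
\int m(a,b,c)\,dc=\ell(a,b),\qquad\int m(a,b,c)\,c\,dc=iT(a-b).
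\]
The operator $T$ is invertible because $S_\Y$ spans the ambient space. Since $m\ge0$, the lemma follows.
\end{proof}

For $a,b\in N_\Y$, let $\tau(a,b)$ be the $V$-component of $a^{-1}b$. For $v\in V$, let $\ind v$ be the number of its negative eigenvalues.

\begin{lma}\label{chart}
Let $a,b\in N_\Y$ be transverse.
\begin{enumerate}
\item If $a^{-1}b=v\in V$, then $m(\infty,a,b)=2\pi\ind v$.
\item If $m(\infty,a,b)<\pi$, then $\tau(a,b)\in\Omega$.
\item We have $m(\infty,a,b)=0$ if and only if $a^{-1}b\in\Omega$.
\end{enumerate}
\end{lma}

\begin{proof}
Write $a^{-1}b=(u,\tau)$. The Cayley transform turns $h(a,b)$ into $\det(H(u,u)+i\tau)$, up to factors that cancel in \eqref{area}. Letting one vertex tend to $\infty$ along $-\R_+e$, we get
\begin{equation}\label{siegel}
m(\infty,a,b)=2\arg\det(\tau+iH(u,u)).
\end{equation}
The branch is the continuous extension of the following one. For $y\in\Omega$ we have $\arg\det(\tau+iy)=\sum\arg(\lambda_j+i)$, with all terms in $(0,\pi)$. Here the $\lambda_j$ are the eigenvalues of $P(y^{-1/2})\tau$, and $P$ is the quadratic representation. This gives (1).

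If the sum equals $\alpha<\pi/2$, then all $\lambda_j\ge\cot\alpha$, that is, $y\le\tau\tan\alpha$. Taking $y=H(u,u)+\eps e$ with $\eps$ small gives (2), and letting $\eps\to0$ gives (3).
\end{proof}

\section{Complementary directions}\label{compl}
In this section we prove Lemma \ref{lma1}. The argument is in the spirit of the theorems of Alexandrov and Zeeman on causal maps \cite{Zee}.

\begin{proof}[Proof of Lemma \ref{lma1}]
We may assume $v,w\neq0$. Write $F(s,t)=F(sv+tw)$ and
\[
A_t(s,s')=F(s',t)-F(s,t),\qquad B_s(t,t')=F(s,t')-F(s,t).
\]
We first show that, for $s\neq s'$ and $t\neq t'$,
\begin{equation}\label{ranks}
\rk A_t(s,s')+\rk B_s(t,t')\le r.
\end{equation}
An automorphism of $\Omega_\X$ takes $v,w$ to orthogonal idempotents. So a triple in their plane is maximal if both of its coordinates are cyclically ordered. For small $\eps>0$ this applies to every ordered subtriple of
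\[
(s,t),\quad(s',t+\eps),\quad(s-2\eps,t+2\eps),\quad(s-\eps,t').
\]
The same is then true of their images under $\phi_g$. By Lemma \ref{chart}(1) and the cocycle identity for $\beta$, the indices of the four cyclically consecutive differences of $F$ add up to $r$. Let $\eps\to0$ along a sequence for which we have almost sure convergence. The differences tend to $\pm A_t(s,s')$ and $\pm B_s(t,t')$. Since the index is lower semicontinuous, \eqref{ranks} follows.

We now restrict all parameters to an arbitrary countable subgroup of $\R$ containing $\mathbb Z$, so that almost surely our statements hold simultaneously. For $s<s'$ and $t<t'$, the four terms in
\[
A_t(s,s')+B_{s'}(t,t')=B_s(t,t')+A_{t'}(s,s')
\]
lie in $\overline\Omega$, and the common sum lies in $\Omega$. By \eqref{ranks}, the ranks on either side add up to exactly $r$. The left side shows that $\rk A_t(s,s')$ does not depend on $s$, and the right side that it does not depend on $s'$. Likewise $\rk B_s(t,t')$ depends only on $s$. It follows that these ranks are constants $p$ and $q$, with $p+q=r$. As $A_t(s,s')$ increases with the interval $[s,s']$, its support $c_t$ depends only on $t$.

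We claim that $c_t$ is constant, and may assume $p>0$. We have $\phi_g(j(v+w))\to\infty$ in probability as $j\to+\infty$. Since $F(j,j)$ is increasing, the smallest eigenvalue $M_j$ of
\[
F(j,j)-F(0,t)=A_t(0,j)+B_j(t,j)
\]
tends to $+\infty$. Let $\lambda_j$ be the smallest nonzero eigenvalue of $A_t(0,j)$. Then $A_t(0,j)\le A'+\lambda_je$ for some $A'\ge0$ of rank less than $p$. The element $A'+B_j(t,j)\ge(M_j-\lambda_j)e$ is singular, so $\lambda_j\ge M_j$. For $t'>t$ we get
\[
M_jc_t\le A_t(0,j)\le A_{t'}(0,j)+B_0(t,t').
\]
Pair this with $e-c_{t'}$ and let $j\to\infty$. We find $c_t\le c_{t'}$, and equality holds because the ranks agree.

So all the $A$'s have one support $c$, and similarly all the $B$'s have one support $c'$. Therefore $\Delta_v\Delta_wF(0)\in V(c)\cap V(c')$. If this subalgebra contained a nonzero idempotent $c''$, then the invertible element $c+c'=(c+c'')+(c'-c'')$ would have rank less than $p+q=r$. Hence the subalgebra is zero.
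\end{proof}

\section{Complex hyperbolic factors}\label{ball}
It remains to prove Lemma \ref{lma2}. Write $\X=\B^n\times\X'$, and let $\iota\colon\B^n\times\D\to\X$ be the product of the identity with the diagonal disc through the base point of $S_{\X'}$. If $\X'$ is a point, $\iota$ is the projection. The map $\iota$ is equivariant and preserves maximal triples. By Fubini's theorem $\phi\circ g\circ\iota$ is tight for almost every $g$, and it suffices to prove the lemma for these maps. So we assume
\[
\X=\B^n\times\D,\qquad \Sigma=S_\X=\partial\B^n\times\T,
\]
and write points of $\Sigma$ as $x=(x_1,x_2)$. A tangent vector of $\Sigma$ is \emph{horizontal} if it lies in the complex tangent space of $\partial\B^n$.

We will show that $\phi$ has bounded variation, then that it has no jumps in horizontal directions, and finally that $\Delta_wF$ is constant in these directions.

On the manifold $\Sigma^{(2)}$ of transverse pairs, define the function and the distributional two-form
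\[
L(x,y)=\ell(\phi(x),\phi(y)),\qquad\varpi=d_xd_yL.
\]
One can think of $L$ as an asymmetric distance whose geodesics include the chains. That chains are the geodesics of a Kropina metric was observed in \cite{CMMM}. The form $\varpi$ is familiar from the symplectic approach to Hilbert's fourth problem \cite{AP}.

\begin{lma}\label{linear}
\begin{enumerate}
\item There are $\lambda_1,\lambda_2\ge0$ with sum $r$ such that, almost everywhere,
\[
\int_KL(kx,ky)\,dk=\lambda_1\ell(x_1,y_1)+\lambda_2\ell(x_2,y_2).
\]
\item The coefficients of $\varpi$ are locally finite measures. If $E\subset\Sigma$ is a Borel set with $|\varpi|(E\times\Sigma)>0$, then $|\varpi|(E\times E)>0$.
\end{enumerate}
\end{lma}

\begin{proof}
For a smooth compactly supported probability density $\chi$ on $G$, put $L_\chi(x,y)=\int L(gx,gy)\chi(g)\,dg$. This is smooth, because $G$ is transitive on $\Sigma^{(2)}$. It is nonnegative, and $L_\chi(x,y)+L_\chi(y,x)=2\pi r$. The function
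\[
M_\chi(x,w,y)=L_\chi(x,w)+L_\chi(w,y)-L_\chi(x,y)
\]
is nonnegative and vanishes at every maximal triple. So its differential vanishes there as well.

Let $\Pi$ send $(x,y)\in\Sigma^{(2)}$ to the chain $\mathcal C$ through $x_1,y_1$. This is a fibration over the manifold of chains. Its fibres consist of the transverse pairs in the tori $\mathcal C\times\T$, and they are connected. For maximal $(x,w,y)$ we have $d_yL_\chi(x,y)=d_yL_\chi(w,y)$, and maximality is an open condition within $\mathcal C\times\T$. So $d_yL_\chi(x,y)$ is unchanged when $x$ moves in this torus, and likewise with $x$ and $y$ exchanged. The closed form $\varpi_\chi=d_xd_yL_\chi$ is thus annihilated by all vectors tangent to the fibres. Hence $\varpi_\chi=\Pi^*\sigma_\chi$ for a two-form $\sigma_\chi$.

All this also applies to the $K$-average $\overline L_\chi$ of $L_\chi$. Every rotation of $\mathcal C\times\T$ is induced by an element of $K$. On this torus $\overline L_\chi$ is therefore an additive function of the two angles, so it equals $\lambda_1\ell(x_1,y_1)+\lambda_2\ell(x_2,y_2)$ with $\lambda_j\geq0$ and $\lambda_1+\lambda_2=r$. The field $\partial_{y_2}$ is tangent to the fibres, so $\lambda_2=\partial_{y_2}\overline L_\chi$ does not depend on $x$. By $K$-invariance it is constant. Letting $\chi$ tend to the Dirac mass gives (1).

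Given $(x,y)$, choose $w$, depending continuously on $(x,y)$, with $(x,w,y)$ maximal. With $w$ held fixed, the Hessian of $M_\chi$ in the variables $(x,y)$ is positive semidefinite at this triple. Its off-diagonal block is $-d_xd_yL_\chi$. So $|\varpi_\chi|$ is bounded by a constant times the trace of the Hessian, taken in a $K$-invariant metric. The $K$-average of this trace is the same trace for
\[
\lambda_1m(x_1,w_1,y_1)+\lambda_2m(x_2,w_2,y_2),
\]
which is locally bounded independently of $\chi$. Thus the forms $\varpi_\chi$, and with them the $\sigma_\chi$, are bounded in $L^1_{loc}$.

In the limit we get $\varpi=\Pi^*\sigma$, where $\sigma$ has measure coefficients. So $|\varpi|$ is locally equivalent to the product of $|\sigma|$ with Lebesgue measure on the fibres. Both conditions in (2) then say that $E$ has positive area in $\mathcal C\times\T$ for a set of chains of positive $|\sigma|$-measure.
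\end{proof}

We draw two consequences from (1). First, the law of $g$ is left $K$-invariant and $m$ is $G$-invariant. So for every pairwise transverse triple,
\begin{equation}\label{mean}
\mathbb E\,m(\phi_g(x),\phi_g(y),\phi_g(w))=\lambda_1m(x_1,y_1,w_1)+\lambda_2m(x_2,y_2,w_2).
\end{equation}
This is an analogue, without a lattice, of the formula of Burger and Iozzi \cite{BI2}.

Second, by Lemma \ref{length},
\[
\int_K|\phi(kx)-\phi(ky)|\,dk\le Cr\big(\ell(x_1,y_1)+\ell(x_2,y_2)\big).
\]
Both sides are continuous, so this holds for all transverse pairs. Taking $y=e^{i\theta}x$ shows that the derivative of $\phi$ along the generator $Z$ of $\T$ is a finite measure. The same applies to every $\phi\circ g$, and the conjugates of $Z$ span $\mathfrak g$. Hence $\phi$ has bounded variation.

We recall what we need about such maps from \cite[\S\S3.7, 3.11]{AFP}. Let $\Ha$ be Hausdorff measure of codimension one on $\Sigma$. The jump set $J$ of $\phi$ is countably rectifiable. At $x\in J$ there are a unit conormal $\nu_x$ and distinct approximate limits $\phi^\pm(x)$ on its two sides. Let $\xi$ be a smooth nonvanishing vector field. On almost every orbit of $\xi$, the map $\phi$ has locally bounded variation, and this variation is locally integrable over the orbits. The jumps on such an orbit occur exactly at the points of $J$ where $\nu_x(\xi)\neq0$, and the one-sided limits there are $\phi^\pm(x)$, ordered by the sign of $\nu_x(\xi)$. A null set of orbits meets $\{x\in J:\nu_x(\xi)\ne0\}$ in an $\Ha$-null set. Finally, if $\Psi$ has bounded variation and $E$ is rectifiable with conormal $\nu$, then $d\Psi|_E=(\Psi^+-\Psi^-)\nu\,\Ha|_E$.

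\begin{lma}\label{jumps}
For $\Ha$-almost every $x\in J$, the conormal $\nu_x$ vanishes on the horizontal vectors.
\end{lma}

\begin{proof}
Suppose not. Choose a compact set $E\subset J$ with $0<\Ha(E)<\infty$ on which the conclusion fails and $\nu$ is continuous.

For transverse $x,y$, let $\xi(x,y)$ be the positive tangent at $x$ to $\Pi(x,y)\times\{x_2\}$. If $y_1-x_1$ is proportional to $x_1+z$ with $z\perp x_1$, we may take $\xi(x,y)=i(x_1+z)$. Up to a constant factor, $z$ is the $U$-coordinate of $y$ in a chart with $x=\infty$. So for $x\in E$ the set
\[
P_x=\{y:\nu_x(\xi(x,y))=0\}
\]
is given in this chart by one real affine equation in $z$.

If $x_1\neq x_1'$, then
\begin{equation}\label{fans}
\Ha(P_x\cap P_{x'})=0.
\end{equation}
Indeed, place $x_1$ at $\infty$ and $x_1'$ at $0$, and use coordinates $(z,t_1,t_2)$. By inversion, $P_{x'}$ has an equation $\operatorname{Re}\big(\langle z,z_0\rangle/(t_1+i|z|^2)\big)=\text{const}$ with $z_0\neq0$. It meets each $t_1$-line with $\langle z,z_0\rangle\neq0$ in a finite set. Such lines fill $P_x$ up to a null set, which proves \eqref{fans}.

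Next we study
\[
\Theta_x(y)=\ell(\phi^+(x),\phi(y))-\ell(\phi^-(x),\phi(y)).
\]
For $y=g\infty$, the orbits of $\xi(\cdot,y)$ are the images under $g$ of the $t_1$-lines. By \eqref{mono}, for almost every $g$ and on almost every such line, $u$ is essentially constant and $F$ is essentially nondecreasing. All one-sided limits of $\phi_g$ on the line therefore lie in $N_\Y$. By the facts above and Fubini's theorem, we may shrink $E$ so that the following holds for every $x\in E$ and almost every $y$. The points $a=\phi^-(x)$ and $b=\phi^+(x)$ are transverse to $\phi(y)$. In a chart with $\phi(y)=\infty$, we have $a^{-1}b\in\overline\Omega$ if $\nu_x(\xi(x,y))>0$, and $b^{-1}a\in\overline\Omega$ if $\nu_x(\xi(x,y))<0$.

In the first case put $b_j=b+e/j$, so that $(a,b_j,\phi(y))$ is maximal. For any $c$ transverse to $a$ and $b$, and large $j$, we get
\[
\ell(b_j,c)-\ell(a,c)\ge-\ell(a,b_j)=\ell(b_j,\phi(y))-\ell(a,\phi(y)).
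\]
So $\Theta_x(y)$ is the minimum of $\ell(b,\cdot)-\ell(a,\cdot)$. By Lemma \ref{length} it is at most $-|a-b|/C<0$. In the second case $\Theta_x(y)$ is the maximum of the same function, and it is positive. Thus $\Theta_x$ is essentially constant on each side of $P_x$, with two different values. Consequently $|d\Theta_x|$ is a positive multiple of $\Ha|_{P_x}$.

We can now compute $\varpi$ on $E\times\Sigma$. Let $O\times O'\subset\Sigma^{(2)}$ be open, let $\psi$ be a smooth vector field with compact support in $O'$, and put
\[
\Psi(x)=-\int L(x,y)\operatorname{div}\psi(y)\,dy,\qquad x\in O.
\]
The differential $d\Psi$ is obtained by pairing $\varpi$ with $\psi$, so $\Psi$ has locally bounded variation. Also $\Psi(x)$ is a bounded function of $\phi(x)$. By dominated convergence, this function is continuous at every point of $S_\Y$ that is transverse to almost all $\phi(y)$, and in particular at $\phi^\pm(x)$ for $x\in E$. Hence $\Psi^+(x)-\Psi^-(x)=\langle d\Theta_x,\psi\rangle$ on $E$. As $\psi$ is arbitrary,
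\[
\varpi|_{E\times\Sigma}=\int_E(\delta_x\nu_x)\wedge d\Theta_x\;d\Ha(x).
\]
On $E\times\Sigma$, the measure $|\varpi|$ is therefore equivalent to $\int_E\delta_x\otimes\Ha|_{P_x}\,d\Ha(x)$.

In particular $|\varpi|(E\times\Sigma)>0$, and Lemma \ref{linear} gives $|\varpi|(E\times E)>0$. This means that $\Ha(P_x\cap E)>0$ for a set of $x\in E$ of positive measure. The circles $\{x_1\}\times\T$ are $\Ha$-null, so uncountably many values of $x_1$ occur. By \eqref{fans}, this contradicts $\Ha(E)<\infty$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lma2}]
We have $N_\X=\C^{n-1}\times\R^2$, $e=(1,1)$ and $H(z,z)=(|z|^2,0)$. Fix a unit vector $z_0\in\C^{n-1}$ and put $\eta_\eps=(\eps z_0,0)$. The curves $\eps\mapsto x\eta_\eps$ are horizontal. Fix $\lambda\in\Omega_\Y$, and for $x=(z,t)$ and $x'=(z,t')$ put
\begin{align*}
W(x,x')&=\arctan\langle\lambda,F(x')-F(x)\rangle,\\
D_\eps&=\max\{W(x\eta_\eps,x'\eta_\eps)-W(x,x'),\,0\},\\
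W_s&=W(x-se,x'+se)-W(x,x').
\end{align*}
Let $Q$ be the set of $(g,z,t,t')$ with $(z,t,t')$ in a fixed bounded box, with the product measure. Constants $C$ may depend on the box. We will show that
\begin{equation}\label{goal}
\int_QD_\eps=o(\eps)\qquad\text{as }\eps\downarrow0.
\end{equation}

For $s>0$ we have $W_s\ge0$ by \eqref{mono}. Also $W_s$ is the difference of two translates of a bounded function. So for almost every $(g,z)$, its integral over the box satisfies
\begin{equation}\label{vert}
\int W_s\,dt\,dt'\le Cs.
\end{equation}
Since $u$ depends only on $z$, the terms involving $H$ cancel in the sum
\[
\tau\big(\phi_g(x-se),\phi_g(x\eta_\eps)\big)+\tau\big(\phi_g(x'\eta_\eps),\phi_g(x'+se)\big).
\]
The sum is thus $\big(F(x'+se)-F(x-se)\big)-\big(F(x'\eta_\eps)-F(x\eta_\eps)\big)$. If both of its terms lie in $\Omega$, we get $D_\eps\le W_s$.

The two pairs in $N_\X$ that occur here differ by $(\pm\eps z_0,se)$. By \eqref{mean} and \eqref{siegel}, the expectation of $m(\infty,\cdot,\cdot)$ on the image of either pair is at most $2r\eps^2/s$. Take $s=\delta\eps$, and use Lemma \ref{chart}(2) and Markov's inequality. For every $\delta>0$ we obtain
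\begin{equation}\label{sandwich}
D_\eps\le W_{\delta\eps}\quad\text{outside a subset of $Q$ of measure at most }C\eps/\delta.
\end{equation}

Exhaust $G$ by compact sets $G_R$. Let $Q_R\subset Q$ be defined by requiring that $g\in G_R$ and that $|u(z,t)|+|F(z,t)|\le R$ for almost all $t$ in the range of the box. This is a condition on $(g,z)$ only. By monotonicity of $F$, the measure $\mu_R$ of $Q\setminus Q_R$ tends to $0$ as $R\to\infty$. Using \eqref{vert} and \eqref{sandwich} with a parameter $M$ in place of $\delta$, we get
\[
\int_{Q\setminus Q_R}D_\eps\le C\eps(M\mu_R+1/M).
\]

Let $\theta>0$. On $Q_R$, the points $\phi_g(x)$ and $\phi_g(x')$ stay in a compact subset of $N_\Y$. So there is $\theta'>0$ such that $D_\eps>\theta$ forces $|\phi(gx\eta_\eps)-\phi(gx)|>\theta'$, or the same inequality at $x'$. By Lemma \ref{jumps}, $\phi\circ g$ agrees almost everywhere with a continuous map on almost every line $s\mapsto x\eta_s$. On a bounded part of such a line, the set where the inequality holds is null for small $\eps$. Its length is always at most $\eps/\theta'$ times the variation, which is integrable over the lines and over $G_R$. By dominated convergence, $Q_R\cap\{D_\eps>\theta\}$ has measure $o(\eps)$. Together with \eqref{vert} and \eqref{sandwich} this gives
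\[
\int_{Q_R}D_\eps\le C\eps(\delta+\theta/\delta)+o(\eps).
\]
Hence
\[
\limsup_{\eps\downarrow0}\frac1\eps\int_QD_\eps\le C(\delta+\theta/\delta+M\mu_R+1/M).
\]
Letting in turn $\theta\to0$, $\delta\to0$, $R\to\infty$ and $M\to\infty$ proves \eqref{goal}.

Right translation by $\eta_s$ preserves the measure on the pairs $(x,x')$. Divide $\eta_s$, $s>0$, into many equal steps and apply \eqref{goal} on a larger box. We get $W(x\eta_s,x'\eta_s)\le W(x,x')$ almost everywhere, and replacing $z_0$ by $-z_0$ gives equality. Let $\lambda$ run through a basis of $V_\Y$ and use continuity in probability. It follows that
\[
\Delta_wF(x\cdot(z,0))=\Delta_wF(x)
\]
for all $x\in N_\X$, $z\in\C^{n-1}$ and $w\in V_\X$. Since $n\ge2$, every $v$ on the line of the factor $\B^n$ is a commutator of two elements $(z,0)$. Hence $\Delta_v\Delta_wF=0$.
\end{proof}

This completes the proof of Theorem \ref{main}.

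\section{Maximal representations}\label{reps}
We use two known results. Let $\rho\colon\Gamma\to G_\Y$ be maximal. Then $\rho$ is a tight homomorphism, and by \cite{BIW} there is an equivariant measurable map from any Poisson boundary of $\Gamma$ to $S_\Y$. By \cite{Fur}, the sphere with its Lebesgue measure class is such a boundary. So there is a $\rho$-equivariant map $\phi\colon\partial\B^n\to S_\Y$.

Extend $\beta$ to all triples in $S_\Y$ by radial limits \cite{Cl}. The formula of Burger and Iozzi \cite{BI2}, in the form proved in \cite[\S2.3]{Poz}, says that for every triple of distinct points
\begin{equation}\label{formula}
\int_{\Gamma\backslash SU(n,1)}\beta(\phi(gx),\phi(gy),\phi(gw))\,dg=i_\rho\,\beta(x,y,w),
\end{equation}
where $dg$ is the invariant probability measure.

\begin{proof}[Proof of Corollary \ref{lattice}]
Take $(x,y,w)$ maximal in \eqref{formula}. The right side is $\pi r$, so the integrand equals $\pi r$ almost everywhere.

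A triple $(a_1,a_2,a_3)$ with $\beta=\pi r$ is pairwise transverse. To see this, let $k_j$ be the order of vanishing of $\zeta\mapsto h(\zeta a_j,a_{j+1})$ at $1$, with indices modulo $3$. Apply \eqref{area} to the points $(1-\eps w_j)a_j$ with $\operatorname{Re}w_j>0$, and let $\eps\downarrow0$. The bound $\beta\le\pi r$ gives $\sum k_j\arg(w_j+\bar w_{j+1})\le0$. Conjugating the $w_j$ changes the sign of the sum, so it vanishes identically. Taking $w_1=1+i$, $w_2=1$ and $w_3\to+\infty$ gives $k_1=0$, and similarly $k_2=k_3=0$.

So $\phi$ is tight. By Theorem \ref{main}, it is the boundary map of a tight holomorphic map $f\colon\B^n\to\Y$. For $\gamma\in\Gamma$, the holomorphic maps $f\circ\gamma$ and $\rho(\gamma)\circ f$ have the same boundary values, so they are equal.

The element $\chi(\gamma)=\rho_0(\gamma)^{-1}\rho(\gamma)$ thus lies in the pointwise stabilizer of $f(\B^n)$. This group is compact, and it commutes with the transvections along $f(\B^n)$, which generate the image of $\rho_0$. It follows that $\chi$ is a homomorphism.
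\end{proof}

\end{document}
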